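\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathbf c}
\newcommand{\1}{\mathbf 1}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\En}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ic}{\mathcal I}
\newcommand{\dist}{\operatorname{dist}}

\title{Conformal invariance of the critical Ashkin--Teller model:\\
correlations and operator content}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
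We compute the scaling limit of the correlation functions of the Ashkin--Teller
model on the square lattice, along its critical line and in every bounded simply
connected domain. Mixed correlations of the two spins, of the polarisation and,
in the ferromagnetic regime, of the energy converge to the theta-function
formulas predicted by the $c=1$ orbifold conformal field theory. We also show
that every local observable of the associated six-vertex model either is
negligible to all polynomial orders or rescales to a field of the free boson,
and that the scaling dimensions occur with the multiplicities of the Fock space.
We start from the recently established convergence of the height function to the
Gaussian free field. The main new step is a locality theorem: given the
macroscopic field, the microscopic configuration forgets its surroundings.
\end{abstract}

\section{Introduction}

\subsection{Motivation and overview}

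The Ashkin--Teller model consists of two Ising models coupled through their
energy densities. It has a line of critical points along which exponents vary
continuously. This line passes through the decoupled point and ends at the
four-state Potts model. Physicists have long had a description of the scaling
limit. The polarisation and the energy should be vertex operators of a free
boson \cite{KB}. The two spins should be twist fields of the $\Z_2$ orbifold of
this boson, with correlations given by theta functions of hyperelliptic curves
\cite{Zam,DFMS}.

At the decoupled point, Duminil-Copin, Lis and Qian \cite{DLQ} proved that the
height function of the double random current converges to a Gaussian free field
(GFF), which determines the limit of the clusters. They proposed their strategy
as a route to the spin correlations of the interacting model, which are
non-local in the fermions and have resisted renormalisation methods. The
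geometric part of this programme has now been carried out. The height function,
which is that of a six-vertex model, converges in the plane \cite{DKLM,OA1,OA2}
and in domains \cite{ADHLM,OA2}. Convergence of the current clusters is obtained
in \cite{OA2}, and conformal invariance at the Potts point in \cite{ADHLM2}.

Much less is known about correlation functions. The decoupled point is covered
by Chelkak, Hongler and Izyurov \cite{CHI}, and energy correlations at weak
coupling by Benfatto, Falco and Mastropietro \cite{BFM}. At the Potts point,
exponents were computed in \cite{Cetal}, and the full-plane correlations of one
spin by Chen and Xia \cite{CX}. Alcalde L\'opez, Heeney and Lis \cite{AHL}
conjectured a continuum description of the spins on the whole line, and Aru and
Lupu \cite{AL} computed the two-point function of this continuum object. To our
knowledge, even the exponent $1/8$ of the lattice spin was open away from the
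two special points.

In this paper we identify the limits of these correlations for any number of
points. We also classify the scaling limits of all local observables of the
height function. For the six-vertex model, this addresses the general conjecture
that local observables converge to fields of a conformal field theory (see
\cite[Conjecture~1]{DKLM} and \cite{HKV}, and \cite{ABK} for the discrete GFF).

Convergence of the height function does not by itself say anything about these
questions. A local observable has a vanishing effect on the macroscopic field,
and after renormalisation it could be dominated by degrees of freedom that the
field does not see. Moreover the spins are not functions of the height: they
make it multivalued. The proof has three steps.
\begin{itemize}
\item[(i)] We prove that the conditional law of the microscopic configuration in
a disc, given the macroscopic field, is asymptotically independent of everything
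outside the disc.
\item[(ii)] We deduce the limit of the multivalued height function, and the
weight of each of its topological sectors, by removing spins two at a time.
\item[(iii)] We transfer the spectrum of the dilation semigroup of the GFF to
the lattice by a compactness argument.
\end{itemize}
Step (i) combines the uniqueness of two-valued sets, as used in \cite{DLQ}, with
an observation of the height function in white noise, a device borrowed from
stochastic localisation \cite{Eld}. The probabilistic reading of twist fields in
step (ii) follows \cite{Lup,AL}. Step (iii) is modelled on the three-annulus
arguments of geometric analysis \cite{Sim}.

\paragraph{Notation}
A \emph{polygon} is a simple cycle of $\delta\Z^2$, and a \emph{lattice domain}
is the interior of a polygon. We write $D_\delta\to D$ if the lattice domains
$D_\delta$ are uniformly bounded and converge to $D$ in the Carath\'eodory
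sense. A \emph{disc} is a Jordan domain with smooth boundary. A \emph{ring} is a
set $V\setminus\overline U$, where $U\Subset V$ are discs, and a polygon in this
ring is always meant to surround $U$. We set $\Lambda_r=[-r,r]^2$. We write
$G_D(x,y)\sim-\frac1{2\pi}\log|x-y|$ for the Green's function and
$\mathrm{CR}(x,D)$ for the conformal radius. In lattice expressions, a point
stands for any vertices converging to it. Constants $c,C$ never depend on
$\delta$, and estimates are meant for small $\delta$.

\subsection{Convergence of correlations in the Ashkin--Teller model}

The model assigns to $\sigma,\sigma'\in\{\pm1\}^{D_\delta}$ the weight
\[
\prod_{uv}\exp\big(J(\sigma_u\sigma_v+\sigma'_u\sigma'_v)
+U\sigma_u\sigma_v\sigma'_u\sigma'_v\big).
\]
We impose $\sigma=\sigma'=1$ on $\partial D_\delta$ and write
$\langle\cdot\rangle_{D_\delta}$ for the expectation. Throughout we are on the
critical line $\sinh2J=e^{-2U}$, $U\le J$, and we set
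\[
\cc=\coth 2J\in(1,2],\qquad g=\tfrac8\pi\arcsin(\cc/2)\in(\tfrac43,4].
\]
The decoupled point is $g=2$ and the Potts point is $g=4$. The
\emph{polarisation} is $\tau=\sigma\sigma'$. The \emph{energy} $\epsilon$ of an
edge $uv$ is $\sigma_u\sigma_v+\sigma'_u\sigma'_v$ minus its infinite-volume
mean. Fix an approximation $\mathbb D_\delta$ of the unit disc, and for
$O\in\{\sigma,\tau,\epsilon\}$ let
$\rho_O=\rho_O(\delta)=\langle O(0)\rangle_{\mathbb D_\delta}$.

We normalise the GFF $\Phi$ by its action and covariance
\[
\En(u)=\frac{\pi g}{16}\int|\nabla u|^2,\qquad \sG_D=\frac{8}{\pi g}G_D .
\]
Let $z=(z_1,\dots,z_n)$ be distinct points of $D$. Draw a simple arc $\ell$ that
starts at $z_1$, visits $z_2,\dots,z_n$ and ends on $\partial D$. Let $\ell_j$
be the piece starting at $z_j$. For $k\in\Z^{n-1}$, and with $k_0=k_n=0$, the
\emph{sector} $k$ consists of the functions $u$ on $D\setminus\ell$ that vanish
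on $\partial D$ and whose values on the two sides of $\ell_j$ satisfy
\begin{equation}\label{eq:sector}
u^++u^-=4k_j\quad(j\text{ odd}),\qquad u^+-u^-=4k_j\quad(j\text{ even}).
\end{equation}
These are branches of multivalued functions that are reflected about an even
integer when continued around each $z_j$. Changing $\ell$ only relabels the
sectors. For $n\le1$ there is a single sector.

Let $u_k$ minimise $\En$ in the sector $k$. Let $\Phi^z$ be the centred Gaussian
field whose Cameron--Martin space is the sector $0$, with squared norm $2\En$,
and let $\sP_k$ be the law of $u_k+\Phi^z$. Set
\[
\Theta_g=\sum_ke^{-\En(u_k)},\qquad
\Ic_D(z)=\prod_j\mathrm{CR}(z_j,D)^{-1/8}
\Big(2^{-n}\sum_{s\in\{\pm1\}^n}e^{-\pi\sum_{i<j}s_is_jG_D(z_i,z_j)}\Big)^{1/2}.
\]
Since $u_k$ is linear in $k$, $\Theta_g$ is a Riemann theta constant. Finally,
with $\phi_0(x,r)$ the average of $\Phi$ on the circle of radius $r$ around $x$,
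let
\[
\Psi_\tau(x)=r^{-1/(2g)}\cos\big(\tfrac\pi2\phi_0(x,r)\big),\qquad
\Psi_\epsilon(x)=r^{-2/g}\cos\big(\pi\phi_0(x,r)\big).
\]
Their correlations at distinct points do not depend on $r$ once it is small.

\begin{theorem}[Convergence of correlations]\label{thm:main}
Let $D_\delta\to D$, let $z_1,\dots,z_n,x_1,\dots,x_p$ be distinct points of
$D$, and let $S\subset\{1,\dots,n\}$. Let each $O_i$ be $\tau$ or, if $U\ge0$,
possibly $\epsilon$. Then, as $\delta\to0$,
\begin{equation}\label{eq:main}
\frac{\big\langle\prod_{j\notin S}\sigma_{z_j}\prod_{j\in S}\sigma'_{z_j}
\prod_iO_i(x_i)\big\rangle_{D_\delta}}{\rho_\sigma^n\prod_i\rho_{O_i}}
\to\frac{\Ic_D(z)}{\Theta_2}\sum_{k}\prod_{j\in S}(-1)^{k_{j-1}+k_j}\,
e^{-\En(u_k)}\,\sE_k\Big[\prod_i\Psi_{O_i}(x_i)\Big].
\end{equation}
\end{theorem}

The right-hand side is conformally covariant, with dimensions $1/8$, $1/(2g)$
and $2/g$. For the spin $\sigma$ alone, it is the Ising correlation $\Ic_D$
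multiplied by $\Theta_g/\Theta_2$.

\begin{corollary}[Exponents and full-plane correlations]\label{cor:plane}
The functions $\rho_\sigma$, $\rho_\tau$ and (for $U\ge0$) $\rho_\epsilon$ are
regularly varying, with indices $1/8$, $1/(2g)$ and $2/g$. On $\Z^2$,
\[
\langle\sigma_0\sigma_x\rangle=|x|^{-1/4+o(1)},\qquad
\langle\tau_0\tau_x\rangle=|x|^{-1/g+o(1)},\qquad
\langle\epsilon_0\epsilon_x\rangle=|x|^{-4/g+o(1)}\quad(U\ge0).
\]
For even $n\ge2$,
\[
\rho_\sigma^{-n}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_{\delta\Z^2}\to
\sqrt{\frac2g}\;\frac{\Theta^\C_g}{\Theta^\C_2}\,
\Big(2^{-n}\sum_{s\in\{\pm1\}^n,\ \sum s_j=0}\ \prod_{i<j}|z_i-z_j|^{s_is_j/2}\Big)^{1/2},
\]
where $\Theta_g^\C$ is defined in $\C$, with no boundary condition, as a sum
over $k$ modulo $(1,0,1,\dots,0,1)$.
\end{corollary}

\subsection{Convergence of local observables of the height function}

We use the representation of \cite{Lis,GL}. In a lattice domain $\Omega$,
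consider spins $\tau$ on the vertices, equal to $1$ on $\partial\Omega$, spins
$\tau^\dagger$ on the faces, and a set $\omega$ of \emph{open} interior edges.
Write $u,v$ for the endpoints of an edge $e$, and $f,f'$ for the two faces it
separates. The measure $P_\Omega$ is given by the weight
\begin{equation}\label{eq:weight}
\prod_{e\in\omega}\1\{\tau_u=\tau_v\}
\prod_{e\notin\omega}\1\{\tau^\dagger_f=\tau^\dagger_{f'}\}\,
(\cc-1)^{\1\{\tau_u=\tau_v\}}.
\end{equation}
The \emph{height function} is defined by $h=0$ on $\partial\Omega$ and
$h(f)-h(v)=\tau_v\tau^\dagger_f$ for a vertex $v$ of a face $f$. Thus
$\tau=\cos(\pi h/2)$ and $\tau^\dagger=\sin(\pi h/2)$. After summing over
$\omega$, an edge has weight $\cc$ if $h(u)=h(v)$ and $h(f)=h(f')$, and $1$
otherwise. This is the six-vertex model with weights $(1,1,\cc)$. We view $h$ as
a function on the plane that is constant on the Voronoi cells of vertices and
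faces. For even $a$, the law $P^a_\Omega$ of $h+a$ is called \emph{flat}.

Let $\Oc$ be the space of real functions of finitely many heights that are
invariant under $h\mapsto h+4$. It contains all local functions of the arrows of
the six-vertex model. Its \emph{even} elements, those invariant under
$h\mapsto-h$, correspond to the local functions of $\tau$ and $\epsilon$ in the
Ashkin--Teller model (see Section~\ref{sec:rep}).

Let $\Hc_\Delta$ be the space of real linear combinations of the fields
\[
:\!\partial^{j_1}\Phi\cdots\partial^{j_a}\Phi\;
\bar\partial^{l_1}\Phi\cdots\bar\partial^{l_b}\Phi\;e^{i\pi m\Phi/2}\!:\,,
\qquad m\in\Z,\quad j_i,l_i\ge1,\quad \frac{m^2}{2g}+\sum j_i+\sum l_i=\Delta .
\]
A precise definition is given in Section~\ref{sec:fields}. Let
$\Sigma=\{\Delta:\Hc_\Delta\ne0\}$, a discrete set.

\begin{theorem}[Operator content]\label{thm:content}
Every $O\in\Oc$ has a dimension $\Delta_O\in\Sigma\cup\{\infty\}$, and the
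following holds.
\begin{enumerate}
\item If $\Delta_O<\infty$, there is a normalisation
$\rho_O=\delta^{\Delta_O+o(1)}$ such that every sequence $\delta\to0$ has a
subsequence along which $O/\rho_O$ converges to a nonzero field
$\Psi_O\in\Hc_{\Delta_O}$. This means that \eqref{eq:main} holds for all such
observables, all domains and all points. (If $n\ge1$, the observables are
required to be even.)
\item If $\Delta_O=\infty$, all correlations of $O$ with observables at
macroscopic distance decay faster than any power of $\delta$.
\item The quotient $\{O:\Delta_O\ge\Delta\}/\{O:\Delta_O>\Delta\}$ has dimension
$\dim\Hc_\Delta$, which is the coefficient of $q^\Delta$ in
$\sum_{m\in\Z}q^{m^2/(2g)}\prod_{j\ge1}(1-q^j)^{-2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that the normalisations are pure powers; at $g=4$ they are
expected not to be. For $U<0$, the proof yields an even local observable that
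converges to $\Psi_\epsilon$, but we do not show that the nearest-neighbour
energy is one. Apart from $\sigma$ and $\sigma'$, we do not treat Ashkin--Teller
observables outside $\Oc$, such as $\sigma_u\sigma_v-\sigma'_u\sigma'_v$.
\end{remark}

\paragraph{Organization}
Section~\ref{sec:input} lists the results that we take from the literature, and
Section~\ref{sec:discrete} collects discrete estimates. The locality theorem is
proved in Section~\ref{sec:local}. Section~\ref{sec:spin} treats the spins, and
Section~\ref{sec:obs} treats local observables and completes the proofs.

\section{Input from earlier work}\label{sec:input}

Convergence of fields always means convergence of the finite-dimensional
distributions of $h(f)=\int hf$, for smooth compactly supported $f$.

\begin{theorem}[Averous, Duminil-Copin, He, Lammers, Manolescu
\cite{ADHLM}]\label{thm:gff}
If $\Omega_\delta\to\Omega$, then under $P_{\Omega_\delta}$ the height function
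converges to the zero boundary GFF with covariance $\sG_\Omega$.
\end{theorem}

This is the theorem on even domains of \cite{ADHLM}. It is proved there for
every $\cc\in[1,2]$ at which the full-plane height function converges to the
GFF. That hypothesis is established in \cite{DKLM} for $\cc\in[\sqrt3,2]$, in
\cite{GMT} at and near $\cc=\sqrt2$, and in \cite{OA1,OA2} on the whole
interval. The references \cite{ADHLM,DKLM,OA1,OA2} are recent preprints. We use
them only through Theorem~\ref{thm:gff}, at the given $\cc$ and at $\sqrt2$.

\begin{theorem}[Circuit estimate \cite{DKMO}; see also \cite{GL}]\label{thm:rsw}
For $r/\delta$ large, with $P_{\Lambda_{2r}}$-probability at least $c$ there is
an open polygon with $\tau=-1$ surrounding $\Lambda_r$.
\end{theorem}

In \cite{DKMO} this is stated for circuits on which $h$ exceeds a given
constant, from which the form above follows by property (I) below.

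\begin{theorem}[Two-valued sets \cite{ASW,Sep}]\label{thm:tvs}
Let $A$ be a local set of a zero boundary GFF $\Phi$ in $\Omega$. Suppose that
$A\cup\partial\Omega$ is connected, that $A$ has locally upper Minkowski
dimension less than $2$, and that the conditional mean of $\Phi$ equals $2$ or
$-2$ on each component of $\Omega\setminus A$. Then $A$ and these values are
measurable functions of $\Phi$.
\end{theorem}

Indeed the dimension bound makes $A$ thin, so it is the two-valued set with
values $\pm2$.

\begin{theorem}[Chelkak, Hongler, Izyurov \cite{CHI}]\label{thm:chi}
At $g=2$, if $D_\delta\to D$ and the boundaries converge in the Hausdorff sense,
then $\rho_\sigma^{-n}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_{D_\delta}
\to\Ic_D(z)$.
\end{theorem}

\section{Preliminaries on discrete models}\label{sec:discrete}

\subsection{Representations and monotonicity}\label{sec:rep}

We call $(\tau,\omega)$ the \emph{folded configuration}. Each open cluster has a
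colour, its value of $\tau$. \emph{Dual clusters} are formed by joining faces
across closed edges. Given the folded configuration, $\tau^\dagger$ is an
independent uniform sign on each dual cluster. The height is constant on
clusters of both kinds, and changes by $\pm1$ across the \emph{interfaces} that
separate them. Under $P_\Omega$, we declare everything on and outside
$\partial\Omega$ open and of colour $+$. Two properties follow from
\eqref{eq:weight}.
\begin{itemize}
\item[(M)] Given an open polygon and everything outside it, the law inside is
flat.
\item[(I)] An edge between faces of heights $a-1$ and $a+1$ is open, at height
$a$. Hence two nested polygons, with $h>a$ on one and $h<a$ on the other, are
separated by an open polygon at height $a$, for every even $a$.
\end{itemize}

\paragraph{Spin insertions}
Up to a constant, the Ashkin--Teller weight of an edge is $1$ if
$\tau_u\ne\tau_v$, and $\cc+\sigma_u\sigma_v$ otherwise. Expand in the variables
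$\sigma_u\sigma_v$ and sum over $\sigma$. In the presence of
$\sigma_{z_1}\cdots\sigma_{z_n}$, this gives a sum over edge sets $\eta$ whose
interior vertices of odd degree are the $z_j$. Choose a lattice path $\ell$ as
in \eqref{eq:sector}, and let $\tau^\dagger$ change sign across the symmetric
difference of $\eta$ and $\ell_1\cup\ell_3\cup\cdots$. We obtain the
\emph{twisted} version of \eqref{eq:weight}, in which closed edges of
$\ell_1\cup\ell_3\cup\cdots$ require $\tau^\dagger_f=-\tau^\dagger_{f'}$.

So $\langle\prod\sigma_{z_j}\rangle$ is the total twisted weight divided by the
total untwisted weight. The height function is now defined on the domain slit
along $\ell$, and satisfies \eqref{eq:sector} for a random $k$. In particular
\begin{equation}\label{eq:sign}
\tau_{z_j}=(-1)^{k_{j-1}+k_j}.
\end{equation}
Away from the $z_j$, each branch of $h$ has the six-vertex weights. The folded
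marginal of the twisted measure is $P_\Omega$ restricted to the event that no
dual circuit surrounds an odd number of the $z_j$. For instance,
$\langle\sigma_x\rangle=P_\Omega[x\leftrightarrow\partial\Omega]$ and
$\langle\sigma_x\sigma_y\rangle=P_\Omega[x\leftrightarrow y]$.

In the same expansion, a factor $\sigma_u\sigma_v+\sigma'_u\sigma'_v$ becomes
$2\cc^{\pm1}\1\{\tau_u=\tau_v\}$, with exponent $+1$ if $uv\in\eta$ and $-1$
otherwise. As $\cc>1$, local functions of $\tau$ and $\epsilon$ correspond in
this way to all local functions of $(\tau,\eta)$, that is, to the even elements
of $\Oc$.

\paragraph{Monotonicity of folded configurations}
A \emph{folded conditional} outside a set is obtained from \eqref{eq:weight},
with arbitrary values of $\tau$ on $\partial\Omega$, by fixing $\omega$ on the
edges outside this set and $\tau$ at their endpoints. Order folded
configurations by $(\tau,\omega^+,-\omega^-)$, where $\omega^\pm$ are the open
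edges of each colour.

Folded conditionals are positively associated, and increasing in the colours and
connections imposed by the conditioning \cite{GL}. Let us recall why. The weight
of $\tau$ is a product of two Ising partition functions
$\sum_\sigma\prod(\cc+\sigma_u\sigma_v)$, one on the edges spanned by each
colour. Adding an edge multiplies such a function by
$\cc+\langle\sigma_u\sigma_v\rangle\ge1$, which increases with the edge set and
the wiring. So the law of $\tau$ satisfies the conditions of FKG and Holley.
Given $\tau$, the $\omega^\pm$ are independent FK--Ising models on the two
colour classes.

By monotonicity, Theorem~\ref{thm:rsw} holds for both colours under every folded
conditional outside $\Lambda_{2r}$. We can also glue overlapping circuits. Hence
an open path of given colour following a given curve has probability at least
$c$, whatever the folded configuration outside a neighbourhood of the curve.
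This remains true if a set is conditioned to be open of that colour. We call
these bounds \emph{crossing estimates}. They give an open polygon of given
colour in $\Lambda_R\setminus\Lambda_r$ with probability at least $1-C(r/R)^c$.

Let $E$ be an increasing folded event in $U\Subset V$. Let $P^{\max}$ be the
conditional in which everything outside $V$ is open and $+$, and let $p$ be the
least conditional probability of an open $+$ polygon in $V\setminus\overline U$.
Conditioning on the outermost such polygon gives
\begin{equation}\label{eq:mix}
p\,P^{\max}[E]\le P[E\mid\text{folded configuration outside }V]\le P^{\max}[E].
\end{equation}
In the same way, $\pi(r):=P_{\Lambda_r}[0\leftrightarrow\partial\Lambda_r]$
satisfies
\begin{equation}\label{eq:arm}
\pi(2r)\ge c\,\pi(r),\qquad
\langle\sigma_x\rangle_\Omega\asymp\pi(\dist(x,\partial\Omega)),\qquad
P[0\leftrightarrow\partial\Lambda_r]\le2\pi(r),
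\end{equation}
where in the last bound $P$ is any folded conditional outside $\Lambda_r$.

\paragraph{Monotonicity of heights}
A \emph{boundary condition} on a polygon consists of heights on its vertices and
positive weights for the height of each adjacent face. This covers flat
measures, and conditioning on all heights on one side of the polygon. A
\emph{$K$-polygon} is a polygon on which $|h|\le K$, and the corresponding
boundary condition is called \emph{$K$-bounded}.

The six-vertex weight of an edge is $\cc^{1-(h(u)-h(v))^2/4-(h(f)-h(f'))^2/4}$,
which is log-supermodular. Let $P$ have a $K$-bounded boundary condition, and
let $P^\pm$ be the flat measures on the same domain at heights $\pm K'$, where
$K'\in4\Z$ and $K'\ge K+2$. Then
\begin{equation}\label{eq:holley}
P^-\preceq P\preceq P^+,
\end{equation}
where $P\preceq P'$ means $P'(h\vee h')P(h\wedge h')\ge P(h)P'(h')$. The
boundary weights play no role here, since the heights of boundary faces are
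deterministically ordered. This relation implies stochastic domination and a
monotone likelihood ratio. It is preserved by taking marginals, and by
multiplying both measures by the same single-site weights \cite{KR}.

\subsection{Counting interfaces}

\begin{lemma}\label{lem:count}
The following numbers exceed $K$ with probability at most $Ce^{-cK}$.
\begin{itemize}
\item[(a)] The number of dual clusters of a rectangle $R$ of given aspect ratio
that join its top to its bottom, under any folded conditional outside the
concentric rectangle $2R$.
\item[(b)] The number of interfaces surrounding $B(x,r)$ under $P_\Omega$, if
$\dist(x,\partial\Omega)/r$ is bounded.
\end{itemize}
Moreover there is $L$ such that the number $n$ of dual clusters of
$\Lambda_{Lr}\setminus\Lambda_r$ that cross this annulus satisfies
$E[4^n]\le C$, under any folded conditional outside the annulus.
\end{lemma}

\begin{proof}
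(a) Reveal from left to right the dual clusters that touch the top. When a
crossing one is found, the region to its right is unexplored, and is bounded on
the left by an open path of one colour. With conditional probability at least
$c$, an open path of this colour joins it to the right side. In that case there
is no further crossing.

(b) Let $\gamma_0=\partial\Omega$. Let $\gamma_{j+1}$ be the outermost open
polygon around the ball that lies inside $\gamma_j$ and is not connected to it.
By (M) and the crossing estimates, $\gamma_j$ is connected to the ball with
conditional probability at least $c$, and then the sequence stops.

For the last claim, (a) bounds by $Ce^{-cK}$ the conditional probability of $K$
crossing clusters in each of $m\asymp\log L$ separated dyadic annuli. So
$P[n\ge K]\le(Ce^{-cK})^m$, and we take $L$ large.
\end{proof}

\begin{corollary}\label{cor:tight}
Let $D_\delta\to D$, and let $W$ be $D$ minus finitely many disjoint closed
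boxes that cover the $z_j$. Let $\mu_\delta$ be measures on twisted
configurations in $W$ such that $\mu_\delta[E]\le CP_{D_\delta}[E]^{1/2}$ for all
folded events $E$ in $W$. Fix a ring in $W$ and a branch of $h$ in it. Then,
outside an event of measure at most $Ce^{-cK}$, we have $|k|\le K$ and the ring
contains a $K$-polygon.
\end{corollary}

\begin{proof}
If $m$ dual clusters cross a rectangle vertically, some curve crosses it
horizontally and meets at most $2m$ interfaces. Glue such curves in finitely
many rectangles into a connected network. We choose it to contain a closed curve
in the ring, generators of the fundamental group of $W$, and a closed curve
$\gamma$ surrounding all the boxes. Join $\gamma$ to $\partial D_\delta$ by a
curve outside $\gamma$ that crosses only interfaces surrounding $\gamma$. Note
that $|h|$ is single-valued outside $\gamma$. The sector and the heights on the
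network are bounded by a constant times the number of interfaces crossed. This
number is a folded quantity, with exponential tails by Lemma~\ref{lem:count}.
\end{proof}

The same proof applies in the full plane, and inside a box under a folded
conditional. There $h$ is only defined modulo $4$. We then fix the additive
constant at a point of a closed curve $\gamma$ as above, surrounding the region
under consideration.

\subsection{Two comparison estimates}

Let $\beta$ be a boundary condition on a polygon, and $\alpha$ one on a polygon
inside it. Let $Z(\beta)$ be the partition function inside $\beta$, and
$Z(\alpha,\beta)$ the one between the two polygons. A related comparison of
folded patterns appears in \cite{OA2}.

\begin{lemma}[Harnack inequality]\label{lem:harnack}
Fix $K$ and two nested rings with disjoint closures. Let $\alpha$ be a
$K$-bounded boundary condition in the inner ring. Let $\beta,\beta'$ be
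$K$-bounded boundary conditions in the outer ring, with $Z(\beta')>0$. Then
\[
Z(\alpha,\beta)\le C\,Z(\beta)\,Z(\alpha,\beta')/Z(\beta').
\]
\end{lemma}

\begin{proof}
First let $\gamma,\gamma'$ be nested polygons of macroscopic size at height $0$,
separated by a fixed ring. Let $E_\gamma$ be the event that $\gamma$ is open and
$+$. The flat measure between the polygons is $P_{\gamma'}[\,\cdot\mid E_\gamma]$,
conditioned further on $h(\gamma)=0$. The latter event has probability at least
$c$, because it holds when $\gamma\leftrightarrow\gamma'$. Thus
\begin{equation}\label{eq:flatflat}
Z(\gamma,\gamma')/Z(\gamma')\asymp P_{\gamma'}[E_\gamma]/Z(\gamma).
\end{equation}
By \eqref{eq:mix}, this depends on $\gamma'$ only up to a bounded factor.

Next we claim that, with bounded boundary conditions on one or two polygons, a
given ring in between contains a polygon with $h\ge a$ with probability at least
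$c(a)$. By \eqref{eq:holley} we may assume that the boundaries are flat at the
same height. By the FKG inequality for $h$ we may assume that the ring is a
small contractible one. With probability at least $c$, it contains an open $+$
polygon connected to both boundaries. Inside an open polygon at height $b$, a
slightly smaller ring contains an open polygon of the other colour with
probability at least $c$. By symmetry, its height is at least $b+2$ with
probability $1/2$. Iterating proves the claim.

Take an even $a>K$. By the claim and (I), with probability at least $c$ an open
polygon at height $a$ surrounds a given ring. Condition on the outermost one and
apply the claim to $-h$. We find that, with probability at least $c$, an open
polygon at height $0$ surrounds the ring. Decomposing according to the outermost
such polygon $\gamma'$,
\[
Z(\alpha,\beta)\asymp\sum_{\gamma'}w_\beta(\gamma')Z(\alpha,\gamma'),\qquad
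Z(\beta)\asymp\sum_{\gamma'}w_\beta(\gamma')Z(\gamma'),
\]
with the same weights $w_\beta\ge0$. The same argument from the inside gives
$Z(\alpha,\gamma')\asymp\sum_\gamma w_\alpha(\gamma)Z(\gamma,\gamma')$. The
lemma now follows from \eqref{eq:flatflat}.
\end{proof}

\begin{lemma}[Insensitivity to the boundary]\label{lem:continuity}
Let $V\Subset V'\Subset V''$ be discs. Consider $m$ nested rings in
$V''\setminus\overline{V'}$ with disjoint closures. For each small $\delta$, one
of these rings $T$ has the following property. The laws of $h|_V$ modulo $4$
under $P_\gamma$, for all polygons $\gamma$ in $T$, are within $C/m$ of each
other in total variation. The constant $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
Take lattice domains $V\Subset B\Subset B'\Subset V'$, and let $\xi$ be the
folded configuration in $B'$. Let $\gamma'$ lie inside $\gamma$. Then
$P_{\gamma'}$ is $P_\gamma$ conditioned on an increasing event, so
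$P_{\gamma'}(\xi)/P_\gamma(\xi)$ is increasing in $\xi$. It is therefore at most
$e^{J_1(\gamma')-J_1(\gamma)}$, where $J_1(\gamma)=\log P_\gamma(\xi_{\max})$.
By \eqref{eq:mix}, $J_1$ has bounded oscillation. In particular
$P_\gamma(\xi)\le CP_{V''}(\xi)$.

Partition the vertices of $\partial B$ according to open connections outside
$B$. By planarity, $\xi$ and this partition determine the law of $\tau^\dagger$
in $B$. Let $\kappa$ be the number of $-$ blocks minus the number of $+$ blocks.
Given $\xi$, the variable $\kappa$ is increasing, and two ordered configurations
with equal $\kappa$ have equal partitions. The oscillation of $\kappa$ given
$\xi$ is at most the number of open clusters crossing $B'\setminus B$. Hence
$J_2(\gamma)=\sum_\xi P_{V''}(\xi)E_\gamma[\kappa\mid\xi]$ has bounded
oscillation, by Lemma~\ref{lem:count}(a).

Couple the two copies of $\xi$ optimally, and the rest monotonically when they
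agree. The distance between the two laws is then at most
$C(J(\gamma')-J(\gamma))$, where $J=J_1+J_2$. As $J$ is monotone with bounded
oscillation, it varies by at most $C/m$ across one of the rings.
\end{proof}

\section{The locality theorem}\label{sec:local}

\subsection{Statement}

A \emph{cylinder function} is a bounded, uniformly continuous function of
finitely many variables $\Phi(f)$. We pass to subsequences freely. A finite
measure $\mu$ on fields is \emph{free} in an open set $W$ if
\begin{equation}\label{eq:free}
\mu[\varphi(\Phi+\psi)]=\mu\big[\varphi(\Phi)\,e^{\Phi(f)-\En(\psi)}\big],
\qquad f=-\tfrac{\pi g}8\Delta\psi,
\end{equation}
for all $\psi\in C_c^\infty(W)$ and all cylinder functions $\varphi$.

We recall some standard consequences. By a partition of unity, the property is
local in $W$. It makes $\psi\mapsto\Phi(f)$ an isonormal process, so that
$\Phi=\Phi^W+H$, where $\Phi^W$ is a zero boundary GFF and $H$ is independent of
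$\Phi^W$ and harmonic in $W$. By the Cameron--Martin theorem, all nonzero free
measures are thus equivalent on a disc $V\Subset W$. The equivalence is uniform
over families for which $H$ is locally tight. The harmonic part of $\Phi$ in $V$
is called the \emph{trace} of $\Phi$ on $\partial V$. It is determined by the
field on either side of $\partial V$.

A sequence of measures $\mu_\delta$ with bounded masses is \emph{regular} in $W$
if two conditions hold. First, inside any polygon whose interior is compactly
contained in $W$, the conditional law of $h$ is the six-vertex model. Second,
for each ring in $W$, the event that it contains no $K$-polygon has measure at
most $Ce^{-cK}$. Corollary~\ref{cor:tight} will provide the second condition.

\begin{theorem}[Locality]\label{thm:local}
\begin{itemize}
\item[(i)] A sequence that is regular in $W$ has subsequential limits, and these
are free in $W$.
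\item[(ii)] Let $V$ be a disc, and let $X_\delta$ be uniformly bounded functions
of $h|_V$. There are a subsequence and a bounded measurable function $F$ of
$\Phi|_V$ with the following property. For every sequence $\mu_\delta\to\mu$
that is regular in a neighbourhood of $\overline V$, we have
$\mu_\delta[X_\delta]\to\mu[F]$.
\end{itemize}
\end{theorem}

Part (i) is close to the harmonicity theorem of \cite{ADHLM} and to the
screening estimate of \cite{OA2}; we derive it directly from
Theorem~\ref{thm:gff}. The point of part (ii) is that $X_\delta$ is an arbitrary
function of the lattice configuration, and that $F$ does not depend on
$\mu_\delta$.

The existence of limits follows from \eqref{eq:holley} and
Theorem~\ref{thm:gff}. Indeed, under a $K$-bounded boundary condition and for
$f\ge0$, the variable $h(f)$ lies stochastically between two asymptotically
Gaussian variables. So any limit satisfies
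\begin{equation}\label{eq:l2}
\sE[\Phi(f)^2]\le C_K\|f\|_2^2 .
\end{equation}
For a regular sequence, we split $f$ into pieces with small supports and
condition on a $K$-polygon around each piece. It follows that
$f\mapsto\Phi(f)$ is continuous in measure for the $L^2$ norm on compact sets.
It also follows that $\Phi(f)$ has exponential tails, uniformly over $f$ with
support in a compact set and such that $|f|$ has bounded mass and logarithmic
energy.

\subsection{Observing the height function in white noise}

In this subsection $\Omega_\delta\to\Omega\Supset V$, and $P_\delta\to\sP$ is a
sequence of measures in $\Omega_\delta$ with $K$-bounded boundary conditions.
Let $\mathsf w$ be an independent white noise on $V$. For $t>0$, set
\[
y=h|_V+t^{-1/2}\,\mathsf w .
\]
Conditioning on $y$ multiplies the law of $h$ by
$\exp(t(h,y)-\frac t2\|h\|_{L^2(V)}^2)$. This is a product of single-site
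weights, so it preserves \eqref{eq:holley}.

\begin{lemma}\label{lem:tv}
For fixed $t$, the law of $y$ converges in total variation to that of
$\Phi|_V+t^{-1/2}\mathsf w$.
\end{lemma}

\begin{proof}
Since the laws converge weakly, it suffices to show that they are precompact in
total variation. The loops of generation $0$ are the maximal open polygons at
heights $\pm K'$. Inside a loop of generation $j$ at height $a$, the loops of
generation $j+1$ are the maximal open polygons at heights $a\pm2$. Given
everything on and outside the loops of one generation, their interiors are
independent and flat. Let $h_j$ be $h$, with the interior of each loop of
generation $j$ replaced by the height of that loop. By (I), $|h_0|\le K'$ and
$|h_{j+1}-h_j|\le2$.

We first show that each $h_j$ is tight in $L^2(V)$. In a flat domain containing
$B(x,r)$, an open polygon of the opposite colour surrounds $B(x,\varepsilon)$
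with probability at least $1-C(\varepsilon/r)^c$. On this event the ball lies
inside a loop of the next generation. The heights of successive loops around $x$
form a simple random walk. So under $P^-$, and hence under $P_\delta$, the ball
$B(x,\varepsilon)$ is surrounded by a polygon with $h>K'$, with probability
tending to $1$ as $\delta\to0$ and then $\varepsilon\to0$. It follows that $h_j$
is constant on $B(x,\varepsilon)$ with probability tending to $1$. As $h_j$ is
bounded, it is tight in $L^2(V)$. Therefore the laws of $h_j+t^{-1/2}\mathsf w$
are precompact in total variation.

Given generation $j$, we have $h_{j+1}-h_j=\sum_\gamma v_\gamma$, where the
$v_\gamma$ are independent, symmetric, bounded by $2$, and supported in the
disjoint loops $\gamma$. Let $v'_\gamma$ be an independent copy, and let
$|\gamma|$ be the area of the cells inside $\gamma$. The relative entropy of
$h_{j+1}+t^{-1/2}\mathsf w$ with respect to $h_j+t^{-1/2}\mathsf w$ is at most
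the logarithm of the second moment of the density, which is
\[
\sum_\gamma\log E\,e^{t(v_\gamma,v'_\gamma)}
=\sum_\gamma\log E\cosh\big(t(v_\gamma,v'_\gamma)\big)
\le8t^2\sum_\gamma|\gamma|^2 .
\]
In any flat domain, with probability at least $c$, a given point is surrounded
by an open circuit that is connected to the boundary and has at most half the
diameter of the domain. The next loop around the point, if any, then lies inside
this circuit. (For domains of bounded lattice size, we use instead the event
that all edges are open.) Hence $E\sum_\gamma|\gamma|^2\le Ce^{-cj}$. By
Pinsker's inequality, the laws of $y$ and of $h_j+t^{-1/2}\mathsf w$ are within
$Ct\,e^{-cj/2}$, uniformly in $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(i)]
We start with $P_\delta$ as above. Let $q$ and $q^+$ be the densities of $y$
under $P_\delta$ and $P^+$ with respect to its law under $P^-$. Fix a
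nonnegative $\psi\in C_c^\infty(V)$. The derivative of $\log q$ in the direction
$\psi$ is $t(E[h(\psi)\mid y]-E^-[h(\psi)\mid y])$, and similarly for $q^+$. So
\eqref{eq:holley} gives
\[
q(y)\le q(y+\psi)\le q(y)\,q^+(y+\psi)/q^+(y).
\]
By Lemma~\ref{lem:tv}, these inequalities hold almost everywhere for the
limiting densities.

Under the limits $\sP^\pm$, the field $y$ is Gaussian with mean $\pm K'$ and
covariance $\sG+1/t$, where $\sG$ is $\sG_\Omega$ acting on $L^2(V)$. Its law is
equivalent to that of $t^{-1/2}\mathsf w$. Let $f$ be as in \eqref{eq:free}, so
that $\psi=\sG f$. Then $f_t=(\sG+1/t)^{-1}\psi$ tends to $f$ in $L^2(V)$ as
$t\to\infty$. Since $\int f=0$,
\[
q^+(y+\psi)/q^+(y)=\exp\Big(2K'\int f_t\Big)\longrightarrow1 .
\]
Thus $q(y+\psi)=(1+o(1))\,q(y)$, uniformly. The Cameron--Martin formula for
$\sP^-$ now gives, for $\varphi\ge0$,
\[
\sE[\varphi(y+\psi)]=(1+o(1))\,
\sE\big[\varphi(y)\,e^{(y,f_t)-\frac12(\psi,f_t)}\big].
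\]
Let $t\to\infty$. By \eqref{eq:l2} and Fatou's lemma, we obtain \eqref{eq:free}
with $\ge$ in place of $=$. The same inequality holds for $-\psi$, and
translating it by $\psi$ gives the reverse inequality. So $\sP$ is free in
$\Omega$.

Now let $\mu_\delta$ be regular, and let $\psi$ be supported in a small ball.
Suppose first that $\varphi$ is a product of a function of the field inside a
ring around the ball and a function of the field outside this ring. Condition on
the outermost $K$-polygon in the ring. By compactness, the case just treated
holds uniformly in the polygon and its boundary condition. Letting $K\to\infty$
gives \eqref{eq:free} for such $\varphi$. The ring can be taken arbitrarily
thin, so the general case follows from the continuity of $f\mapsto\Phi(f)$.
\end{proof}

\subsection{Flat boundary conditions}

Let $X_\delta$ be functions of $h|_V$ with $|X_\delta|\le1$. Consider flat
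measures $P_\delta\to\sP$ in $\Omega_\delta\to\Omega\Supset V$. Along a
subsequence, the signed measures $X_\delta P_\delta$ converge to $F\sP$, for some
function $F(\Phi)$ with $|F|\le1$. We call $F$ the \emph{image} of $X_\delta$.

The sequence $(1+X_\delta)P_\delta$ is regular in $\Omega\setminus\overline V$.
So by Theorem~\ref{thm:local}(i), $F$ is invariant under translation by
$C_c^\infty(\Omega\setminus\overline V)$. It is therefore a function of
$\Phi|_V$.

\begin{proposition}\label{prop:flat}
The image is the same for all sequences of flat measures whose boundary height
is a fixed multiple of $4$.
\end{proposition}

\begin{proof}
We may assume that $X_\delta$ is invariant under $h\mapsto h+4$. Indeed, fix
$f\in C_c^\infty(V)$ with $\int f=1$. On the event that $h(f)$ lies in a given
interval of length $3$, any $X_\delta$ agrees with an invariant function, and so
their images agree on the corresponding event. We first take the boundary height
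to be $0$.

\emph{Step 1: the first loops are determined by the field.} Let $A_\delta$ be
the complement of the interiors of the maximal open polygons at heights $\pm2$.
Let $(\Phi,A)$ be a subsequential limit, with $A$ a Hausdorff limit, and keep
track of the heights of the loops.

Let $W\Subset\Omega$ be open. Weight $P_\delta$ by a bounded continuous function
of $A_\delta$ that vanishes when $A_\delta$ meets $\overline W$. By (M) the
result is regular in $W$, so its limit is free in $W$. By
\cite[Lemma~3.9]{SS}, this means that $A$ is a local set. Each component of
$\Omega\setminus A$ is a Carath\'eodory limit of loops. It is thus simply
connected, and by Theorem~\ref{thm:gff} the field in it is a GFF with boundary
value $\pm2$. As in the proof of Lemma~\ref{lem:tv}, $A$ meets
$B(x,\varepsilon)$ with probability at most $C\varepsilon^c$. So
Theorem~\ref{thm:tvs} applies, and $A$ and its boundary values are functions of
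$\Phi$.

\emph{Step 2: a loop in a good ring.} Fix discs
$V\Subset V'\Subset V''\Subset\Omega$ and an integer $m$. Let
$T=V_2\setminus\overline{V_1}$ be the ring given by Lemma~\ref{lem:continuity},
which along a subsequence does not depend on $\delta$. Choose discs
$V_1\Subset V_1'\Subset V_2'\Subset V_2$. Let $E$ be the event that some
component of $\Omega\setminus A$ contains $V_1'$ and is compactly contained in
$V_2'$.

The event $E$ has positive probability. Indeed, by the crossing estimates, with
probability at least $c$ a thinner ring contains an open $+$ polygon connected
to $\partial\Omega_\delta$, and an open $-$ polygon inside it. Choose events
$E_\delta$, depending on $A_\delta$, such that $(A_\delta,\1_{E_\delta})$
converges to $(A,\1_E)$. By Step 1, $\1_{E_\delta}$ is approximated in $L^1$ by
cylinder functions of $h$. Hence
\begin{equation}\label{eq:cond}
E_{P_\delta}[X_\delta\varphi(h)\mid E_\delta]\longrightarrow
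\sE[F\varphi(\Phi)\mid E]
\end{equation}
for all cylinder functions $\varphi$. The same holds if we also prescribe the
height of the loop $\gamma$ that surrounds $V$.

The two choices $\pm2$ for this height give laws of $h|_V$ that are exact
translates of each other by $4$. It follows that $F(\Phi+4)=F(\Phi)$. In
particular, the image does not change when the boundary height is shifted by a
multiple of $4$.

\emph{Step 3: removing tentacles.} The loop $\gamma$ could leave $T$ through
thin tentacles, and we check that these have no effect. By maximality, no open
path outside $\gamma$ joins two of its vertices. So two consecutive crossings of
$V_2\setminus\overline{V_2'}$ by $\gamma$ that have the exterior of $\gamma$
between them are separated by a dual crossing. By Lemma~\ref{lem:count}(a), the
number of components of $\operatorname{int}\gamma\setminus\overline{V_2'}$ that
reach $\partial V_2$ is therefore tight.

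On $E_\delta$, each of these components has harmonic measure tending to $0$ in
$\operatorname{int}\gamma$, seen from $V$. By Wolff's lemma
\cite[Section~2.2]{Pom}, it is separated from $V_1$ by a crosscut of vanishing
diameter. Under the flat measure in $\gamma$, with probability tending to $1$,
each of these crosscuts is surrounded by a small open circuit connected to
$\gamma$. So, up to $o(1)$, this measure is a mixture of flat measures at the
same height on polygons in $T$.

\emph{Step 4: conclusion.} Let $P'_\delta$ be another flat sequence, with image
$F'$, and use the same ring $T$ for both. By Step 3 and
Lemma~\ref{lem:continuity}, the conditional laws of $h|_V$ modulo $4$ given
$E_\delta$ and $E'_\delta$ are within $C/m+o(1)$. Apply \eqref{eq:cond} with
periodic $\varphi$, both to $X_\delta$ and to the constant $1$. Since $F$ and
$F'$ are periodic, we get
\[
\sE\big[\,|F-F'|\ \big|\ E\,\big]\le C/m .
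\]
Given $E$, the field is a mixture of GFFs with boundary value $\pm2$ in domains
between $V'$ and $V''$. On $V$, these laws are equivalent to a fixed law,
uniformly in $m$. Letting $m\to\infty$ gives $F=F'$.
\end{proof}

\subsection{General boundary conditions and insertions}

\begin{proof}[Proof of Theorem~\ref{thm:local}(ii)]
Let $F$ be the image of $X_\delta$ under one flat sequence at height $0$. We
first consider $P_\delta\to\sP$ with $K$-bounded boundary conditions in
$\Omega_\delta\to\Omega\Supset V$. All measures are restricted to $V$, and
$\|\cdot\|$ denotes total variation.

Proposition~\ref{prop:flat} holds for every bounded sequence of functions and
along every subsequence. So for each cylinder function $\varphi$ supported in
$V$,
\[
\limsup_{\delta\to0}\|P^+-\varphi(h)P^-\|
\le\sE^-\big|d\sP^+/d\sP^--\varphi\big| ,
\]
and the right-hand side can be made arbitrarily small. Moreover
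$\varphi(h)-\varphi(y)\to0$ in probability as $t\to\infty$, uniformly in
$\delta$. So the joint law of $(h,y)$ under $P^+$ is close to its law under
$P^-$ weighted by a function of $y$ alone. Denoting conditional laws given $y$
by a subscript, we obtain
\[
\lim_{t\to\infty}\limsup_{\delta\to0}E^+\|P^+_y-P^-_y\|=0 .
\]
Since $\sP\ll\sP^+$, Lemma~\ref{lem:tv} shows that this also holds when $y$ is
sampled under $P_\delta$.

By \eqref{eq:holley}, the likelihood ratio of $P_y$ to $P_y^-$ is increasing. So
the distance between them is attained on an increasing event, and therefore
\[
\|P_y-P^-_y\|\le\|P^+_y-P^-_y\| .
\]
Hence $E_{P_\delta}[X_\delta]-E^-[X_\delta\,q(y)]\to0$ as $\delta\to0$ and then
$t\to\infty$. By Lemma~\ref{lem:tv}, $q$ may be replaced by its limit
$\sE^-[d\sP/d\sP^-\mid y]$. If $\varphi$ approximates $d\sP/d\sP^-$ in $L^1$ and
$t$ is large, this is close in $L^1$ to $\varphi(y)$, and thus to $\varphi(h)$.
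As $E^-[X_\delta\varphi(h)]\to\sE^-[F\varphi]$, we conclude that
$E_{P_\delta}[X_\delta]\to\sE[F]$.

Finally, fix a ring around $\overline V$, and take bounded cylinder functions
$\varphi_j$ converging to $F$ in measure. By \eqref{eq:l2}, the limits of
$K$-bounded boundary conditions $\beta$ in this ring are uniformly equivalent on
$V$. So, by compactness,
\[
\lim_{j\to\infty}\limsup_{\delta\to0}\,\sup_\beta
\big|E_\beta[X_\delta-\varphi_j(h)]\big|=0 .
\]
For a regular sequence, condition on the outermost $K$-polygon in the ring and
let $K\to\infty$.
\end{proof}

We need a version of this theorem for unbounded weights. An \emph{insertion} in
a disc $U$ consists of a polygon in $U$ and a real function $X$ of the heights
along it, which replaces the partition function of its interior. An
\emph{environment} is a nonnegative weight on the configurations outside the
polygon. We write $\mu$ for the measure obtained from it by filling the polygon
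with the six-vertex model, and $X\mu$ for the one obtained by using $X$ instead.

Let $U\Subset V\Subset W$ be discs and let $X_\delta$ be insertions in $U$. A
sequence of environments is \emph{admissible} if $\mu_\delta$ is regular in $W$
and $|X_\delta|\mu_\delta$ is regular in $W\setminus\overline U$.

\begin{corollary}\label{cor:insertion}
Suppose that some admissible sequence consists of probability measures. Then,
along a subsequence, there is a function $F$ of the trace on $\partial V$ such
that $X_\delta\mu_\delta\to F\mu$ outside $\overline V$, for every admissible
sequence $\mu_\delta\to\mu$.
\end{corollary}

\begin{proof}
Take two nested rings in $V\setminus\overline U$ with disjoint closures. Let
$\alpha$ be the innermost $K$-polygon in the inner ring and $\beta$ the
outermost $K$-polygon in the outer ring, together with their boundary
conditions. Requiring that both exist changes $X_\delta\mu_\delta$ by at most
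$Ce^{-cK}$. Outside $V$, the restricted measure equals $X^K_\delta\mu_\delta$,
where
\[
X_\delta^K=\1\{\beta\text{ exists}\}\sum_\alpha x_\alpha Z(\alpha,\beta)/Z(\beta)
\]
and $x_\alpha$ is the total weight inside $\alpha$. This is an ordinary function
of $h|_V$.

By Lemma~\ref{lem:harnack}, the quantities
$\sum_\alpha|x_\alpha|Z(\alpha,\beta)/Z(\beta)$ are comparable for all $\beta$.
They have bounded mean in the admissible probability environment, where $\beta$
exists with probability at least $1/2$ if $K$ is large. Hence
$|X_\delta^K|\le C_K$.

Apply Theorem~\ref{thm:local}(ii) to $X^K_\delta$, with $\mu_\delta$ weighted by
cylinder functions supported outside $\overline V$. Average the resulting
function over $\Phi^V$. This gives functions $F^K$ of the trace such that
$X_\delta^K\mu_\delta\to F^K\mu$ outside $\overline V$. For each admissible
limit $\mu$ and for $K_1<K_2$, we have
$\|F^{K_1}-F^{K_2}\|_{L^1(\mu)}\le Ce^{-cK_1}$. All nonzero limits $\mu$ are
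equivalent on the trace, so $F=\lim_KF^K$ does not depend on $\mu$.
\end{proof}

\section{Scaling limit of the spin correlations}\label{sec:spin}

Let $\mu_{k,\delta}$ be the twisted weight restricted to the sector $k$, divided
by $\rho_\sigma^n$ and by the total untwisted weight. In a twisted
configuration, an open arm leaves each $z_j$. So \eqref{eq:arm} gives
\begin{equation}\label{eq:dom}
\sum_k\mu_{k,\delta}[E]\le Cr^{-C}P_{D_\delta}[E]
\end{equation}
for every folded event $E$ outside the boxes of radius $r$ around the $z_j$. By
Corollary~\ref{cor:tight}, the $\mu_{k,\delta}$ are regular away from the $z_j$,
and their masses are at most $Ce^{-c|k|}$. It therefore suffices to treat each
sector separately.

\subsection{The field in a given sector}

\begin{proposition}\label{prop:sector}
Every subsequential limit of $\mu_{k,\delta}$ equals $Z_k\sP_k$ for some
$Z_k\ge0$.
\end{proposition}

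\begin{proof}
Suppose that the limit is nonzero, and normalise it. Apply
Theorem~\ref{thm:local}(i) in small balls to the branches of $h$. We obtain
$\Phi=u_k+\Phi^z+H$, where $H$ is independent of $\Phi^z$, is harmonic in
$D\setminus\{z_1,\dots,z_n\}$, and changes sign around each $z_j$. The function
$\sE|H|$ is subharmonic. So it suffices to show that it tends to $0$ at the
$z_j$ and at $\partial D$.

Let $d$ be the distance from $x$ to $\partial D\cup\{z_1,\dots,z_n\}$. Let $f_x$
be a radial bump function of mass $1$ and radius $d/10$, centred at $x$. Then
\begin{equation}\label{eq:bump}
\Phi(f_x)=u_k(x)+H(x)+\Phi^z(f_x).
\end{equation}
By \eqref{eq:holley}, $\Phi(f_x)$ is controlled by the least $K$ for which there
is a $K$-polygon in $B(x,d/2)\setminus B(x,d/4)$.

Near $z_j$, we extend the network of Corollary~\ref{cor:tight} to this ring,
using $O(\log(1/d))$ further rectangles. By \eqref{eq:dom} with $r\asymp d$, we
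get $\sE[H(x)^2]\le C\log^4(1/d)$. The expansion of $H$ in half-integer powers
of $x-z_j$ therefore has no negative power, and $\sE|H(x)|\to0$ as $x\to z_j$.

Near $\partial D$, we use Lemma~\ref{lem:count}(a) in the ring and
Lemma~\ref{lem:count}(b) to join it to the boundary. If the joining curve meets
the closed curve $\gamma$ of Corollary~\ref{cor:tight}, we follow $\gamma$
instead of entering it. This shows that $\sE[H(x)^2]$ is bounded.

By \eqref{eq:dom}, with probability tending to $1$ as $x\to\partial D$ there is
an open $+$ polygon in $B(x,\sqrt d)\setminus B(x,2d)$. It meets the complement
of $D_\delta$, so it has height $0$. By (M) and Theorem~\ref{thm:gff}, the law
of $\Phi(f_x)$ is then within $o(1)$ of a mixture of centred Gaussians. By
domain monotonicity, their variances are at most
$v=\operatorname{Var}\Phi^z(f_x)$, which is bounded. Hence
$\sE\cos(s\Phi(f_x))\ge e^{-s^2v/2}-o(1)$ for each $s$. By \eqref{eq:bump},
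$\sE\cos(s(u_k+H)(x))\to1$. Since $u_k(x)\to0$, we conclude that $H(x)\to0$ in
probability, and thus in $L^1$.
\end{proof}

\subsection{The weights of the sectors}

\begin{proposition}\label{prop:weights}
We have $Z_0>0$ and $Z_k=Z_0\,e^{-\En(u_k)}$.
\end{proposition}

\begin{proof}
For $n\le1$ this follows from \eqref{eq:arm}. We argue by induction, and let
$n\ge2$.

We claim that there is a disc $U$ that contains exactly two of the points, say
$x$ and $y$, and around which the monodromy of the sector $k$ is trivial. For
$n=2$ this is clear. Otherwise, consider three of the points, and let
$m_1,m_2,m_3$ be the levels of the reflections along standard generators. The
half-twist exchanging the first two points replaces $(m_1,m_2)$ by
$(2m_1-m_2,m_1)$. So it replaces the differences
$(d_1,d_2)=(m_1-m_2,m_2-m_3)$ by $(d_1,d_2+d_1)$. The other half-twist replaces
them by $(d_1-d_2,d_2)$. By Euclid's algorithm, some braid makes one difference
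vanish, which proves the claim.

Removing $x$ and $y$ leaves a sector $k'$ for the other $n-2$ points. We use
primes for the quantities associated with these points. Take discs
$U\Subset V\Subset W$ containing none of them. In $W$, measure heights from the
common reflection level of $x$ and $y$. Then
$\mu_{k,\delta}=X_\delta\mu'_{k',\delta}$ outside $U$, where $X_\delta$ is
$\rho_\sigma^{-2}$ times the partition function with $h^++h^-=0$ along a cut
from $x$ to $y$. This insertion does not depend on the sector, on the other
points, or on $D_\delta$. By Corollary~\ref{cor:insertion}, there is a single
function $F\ge0$ such that
\begin{equation}\label{eq:pair}
Z_k\sP_k=F\cdot Z'_{k'}\sP'_{k'}\quad\text{and}\quad
Z_0\sP_0=F\cdot Z'_0\sP'_0\qquad\text{outside }\overline V .
\end{equation}
The function $F$ is nonzero, because
$\langle\sigma_x\sigma_y\rangle\ge\langle\sigma_x\rangle\langle\sigma_y\rangle
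\ge c\rho_\sigma^2$. Hence $Z_0>0$.

Let $\psi\in C_c^\infty(W)$ agree with $u'_{k'}$ near $\overline V$. Then
$f=-\frac{\pi g}8\Delta\psi$ is supported outside $\overline V$. By
\eqref{eq:pair} and \eqref{eq:free},
\[
\frac{Z_k}{Z'_{k'}}=\sE'_0[F(\Phi+\psi)]
=\sE'_0\big[F\,e^{\Phi(f)-\En(\psi)}\big]
=\frac{Z_0}{Z'_0}\,\exp\Big(\sup_v\big[(f,v)-\En(v)\big]-\En(\psi)\Big),
\]
where $v$ ranges over the sector $0$ for all $n$ points. The functions
$u'_{k'}-\psi+v$ make up the sector $k$. Since $u'_{k'}$ is harmonic,
\[
\En(u'_{k'}-\psi+v)=\En(u'_{k'})+\En(\psi)-(f,v)+\En(v).
\]
So the exponent above equals $\En(u'_{k'})-\En(u_k)$, which completes the
induction.
\end{proof}

\subsection{The common prefactor}

It remains to identify $Z_0$, which we now write $Z_D(z)$. We show that it does
not depend on $g$, and then read it off at the decoupled point.

\begin{proposition}\label{prop:prefactor}
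We have $Z_D(z)=\Ic_D(z)/\Theta_2$.
\end{proposition}

\begin{proof}
Let $R_D(z)$ be the ratio of $Z_D(z)$ at the given $g$ to its value at $g=2$,
along a common subsequence. Let $D'$ be another domain containing
$\overline V$. The second identity in \eqref{eq:pair} gives two expressions for
the same function $F$: one in $D$ with further points $z$, and one in $D'$ with
no further points. Consequently
\begin{equation}\label{eq:cross}
\frac{Z_D(z,x,y)}{Z_D(z)\,Z_{D'}(x,y)}
\end{equation}
is a quotient of two Radon--Nikodym derivatives between centred Gaussian laws of
the trace on $\partial V$. Changing $g$ multiplies all four Gaussian fields by
the same constant, so \eqref{eq:cross} does not depend on $g$. Nor does it
depend on the lattice approximations of the domains. Thus
\[
R_D(z,x,y)=R_D(z)\,R_{D'}(x,y),
\]
and this remains true if at $g=2$ we use approximations as in
Theorem~\ref{thm:chi}, as we do from now on.

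In particular, $R(x,y)=R_D(x,y)$ does not depend on $D$, and is therefore
invariant under lattice translations. Pairing the four points $x,y,x+v,y+v$ in
two ways gives $R(x,y)^2=R(x,x+v)^2$ whenever they are distinct. So $R(x,y)$ is
a constant $R$. Applying the identity to three points shows that $R_D(x)$ is a
constant $R_D$.

We claim that $R_D^2=R$. Let $d=\dist(w,\partial D)$ tend to $0$. The theta
constants for the pair $(x,w)$ tend to $1$, because the capacity of the geodesic
from $x$ to $w$ diverges. So it suffices to show, for every $g$, that
\begin{equation}\label{eq:decouple}
\langle\sigma_x\sigma_w\rangle=(1+o(1))\,\langle\sigma_x\rangle\langle\sigma_w\rangle
\qquad\text{as }\delta\to0\text{ and then }d\to0.
\end{equation}
Let $E_w$ be the event that $w\leftrightarrow\partial D_\delta$ inside
$B(w,d^{3/4})$. Let $E_x$ be the event that $x\leftrightarrow\partial D_\delta$
outside $B(w,d^{1/2})$. Suppose that the rings around $w$ with radii
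$(2d,d^{3/4})$ and $(d^{1/2},d^{1/4})$ both contain open $+$ polygons. Then the
events $\{w\leftrightarrow\partial D_\delta\}$,
$\{x\leftrightarrow\partial D_\delta\}$ and $\{x\leftrightarrow w\}$ coincide
with $E_w$, $E_x$ and $E_w\cap E_x$. By \eqref{eq:arm}, the absence of these
polygons contributes a proportion $o(1)$ of each probability. Finally,
\eqref{eq:mix} gives $P[E_w\mid E_x]=(1+o(1))P[E_w]$. This proves
\eqref{eq:decouple}.

By the definition of $\rho_\sigma$, we have $R_{\mathbb D}(0)=1$. Hence $R=1$,
and $R_D(z)=1$ for all $D$ and $z$. At $g=2$, Proposition~\ref{prop:weights} and
Theorem~\ref{thm:chi} give $Z_D(z)\Theta_2=\Ic_D(z)$.
\end{proof}

We have shown that
\begin{equation}\label{eq:mulimit}
\mu_{k,\delta}\longrightarrow\Ic_D(z)\,\Theta_2^{-1}\,e^{-\En(u_k)}\,\sP_k .
\end{equation}
Since $\sigma'=\sigma\tau$, this and \eqref{eq:sign} prove
Theorem~\ref{thm:main} for $p=0$.

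\section{Scaling limit of local observables}\label{sec:obs}

\subsection{Fields of the free boson}\label{sec:fields}

Let $\sP_*$ be the law of the full-plane GFF modulo $4$, with uniform additive
constant. It is the limit of the GFF modulo $4$ in any domains exhausting the
plane. By conditioning on a large open $+$ polygon and using
Theorem~\ref{thm:gff}, we see that $\sP_*$ is the scaling limit of the
infinite-volume measure.

Let $\Phi_r$ be the trace on the circle of radius $r$ around $0$. Under $\sP_*$,
it is a stationary reversible Markov process in $\log r$. Its mean $\phi_0$ is a
Brownian motion on $\mathbb R/4\Z$, with variance $4/(\pi^2g)$ per unit time.
Its two Fourier coefficients of order $j\ge1$ are Ornstein--Uhlenbeck processes
of rate $j$, and all these processes are independent.

Consider the products of $\cos(\pi m\phi_0/2)$ or $\sin(\pi m\phi_0/2)$ with
Hermite polynomials in the Fourier coefficients. After normalisation, they form
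an orthonormal basis of eigenfunctions $\Psi$: for $r<r'$,
\begin{equation}\label{eq:eigen}
\sE_*[\Psi(\Phi_r)\mid\Phi_{r'}]=(r/r')^{\Delta}\,\Psi(\Phi_{r'}),\qquad
\sE_*[\Psi(\Phi_{r'})\mid\Phi_r]=(r/r')^{\Delta}\,\Psi(\Phi_r).
\end{equation}
We define $\Hc_\Delta$ to be the eigenspace with exponent $\Delta$. The field
$\Psi(x)$ is $r^{-\Delta}\Psi$, evaluated on the trace on $\partial B(x,r)$. By
\eqref{eq:eigen}, its correlations with the field outside this ball do not
depend on $r$. These are the Wick-ordered fields of the introduction.

\subsection{The influence of an observable}

Let $O\in\Oc$ be supported in $\Lambda_R$, in lattice units. Let $O_R$ be its
conditional expectation given $(\tau,\tau^\dagger)$ on and outside
$\partial\Lambda_R$. Define
\begin{equation}\label{eq:norm}
N_O(R)=\sup E\,|O_R| ,
\end{equation}
where the supremum is over all folded conditionals outside $\Lambda_R$. This is
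a seminorm in $O$, and it is nonincreasing in $R$. As seen from outside
$\Lambda_R$, the observable $O$ can be replaced by $O_R$.

\begin{lemma}\label{lem:domination}
Place observables $O_i$ at distinct points $x_i$ away from the $z_j$, and let
$r$ be small. Weight $\sum_k\mu_{k,\delta}$ by $\prod_i|(O_i)_{r/\delta}|$. Then
any folded event $E$ outside the boxes of radius $r$ around the $x_i$ and the
$z_j$ has measure at most
\[
C\,P_{D_\delta}[E]^{1/2}\prod_iN_{O_i}(r/\delta).
\]
For $n=0$, the constant does not depend on $r$. In that case the bound also
holds in the plane, and under any folded conditional outside a set containing
the boxes of radius $Lr$.
\end{lemma}

\begin{proof}
Let $B_i$ be the box of radius $r$ around $x_i$, and let $A_i$ be the annulus
between $B_i$ and the box of radius $Lr$. We choose the cut $\ell$ to avoid
them. Fix the folded configuration outside the $B_i$. The twisted weight
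vanishes unless each $z_j$ has an open arm to distance $r$.

Let $s_i$ be the values of $\tau^\dagger$ on the faces just outside $B_i$. Let
$Z_i(s_i)$ and $Z_i^O(s_i)$ be the partition functions of $B_i$ without and with
$O_i$. Let $\mathcal S_i$ be the set of all $s_i$ that are constant on the dual
clusters of $A_i$. Applying \eqref{eq:norm} in the domain $A_i\cup B_i$ gives
\[
\sum_{\mathcal S_i}|Z_i^O|\le N_{O_i}(r/\delta)\sum_{\mathcal S_i}Z_i .
\]
Let $k_{\rm out}$ be the number of dual clusters that touch no $B_i$. Dropping
the constraints on the $s_i$ that come from outside the $A_i$, we bound the sum
over $\tau^\dagger$ by
\[
2^{k_{\rm out}}\prod_iN_{O_i}(r/\delta)\sum_{\mathcal S_i}Z_i .
\]
Now restore the untwisted constraints. This decreases the number of dual
clusters by at most $\sum_in_i$, where $n_i$ is the number of dual clusters
crossing $A_i$. So the measure of $E$ is at most
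\[
\rho_\sigma^{-n}\prod_iN_{O_i}(r/\delta)\;
E_{D_\delta}\big[2^{\sum n_i}\,\1_E\,\1\{\text{arms at all }z_j\}\big].
\]
We conclude by \eqref{eq:arm}, the Cauchy--Schwarz inequality and
Lemma~\ref{lem:count}.
\end{proof}

By Corollary~\ref{cor:tight}, all environments of Lemma~\ref{lem:domination} are
admissible for an observable $O$ such that $N_O(r/\delta)$ is bounded.

\begin{lemma}\label{lem:limit}
Let $O=O_\delta$ be observables on $\delta\Z^2$ whose supports shrink to $0$.
Suppose that $n(r)=\limsup_\delta N_O(r/\delta)$ is finite for all $r>0$. Along
a subsequence, Corollary~\ref{cor:insertion} gives a function $F_r(\Phi_r)$ for
each $r$. For every basis element $\Psi\in\Hc_\Delta$, there is a number
$a_\Psi$ such that
\begin{equation}\label{eq:coef}
\sE_*[F_r\Psi(\Phi_r)]=a_\Psi r^{-\Delta},\qquad
|a_\Psi|\,r^{-\Delta}\le C_\Psi\,n(r/2).
\end{equation}
If only finitely many $a_\Psi$ are nonzero, then
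$F_r=\sum a_\Psi r^{-\Delta}\Psi(\Phi_r)$. If all of them vanish, then
$N_O(1/\delta)\to0$.
\end{lemma}

\begin{proof}
Outside $B(0,r)$, the measure $|F_r|\sP_*$ is dominated by the limit of the
infinite-volume measure weighted by $|O_{r/(2\delta)}|$. By
Lemma~\ref{lem:domination}, the latter is at most $n(r/2)$ times a regular
sequence, with constants that are invariant under scaling. So, for each Fourier
coefficient $\phi_j$ of $\Phi_r$ with $j\ne0$,
\[
\sE_*\big[\,|F_r|\,e^{c_j|\phi_j|}\,\big]\le C_j\,n(r/2).
\]
This gives the bound in \eqref{eq:coef}. The dependence on $r$ follows from
$F_{r'}=\sE_*[F_r\mid\Phi_{r'}]$ and \eqref{eq:eigen}. The exponential moments
also show that $F_r$ is determined by its coefficients, which gives the second
claim.

For the last claim, choose folded conditionals outside $\Lambda_1$ that nearly
attain $N_O(1/\delta)$. Restrict them to either sign of $O_{1/\delta}$. These
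are admissible environments. So if $F_r=0$ for small $r$, the expectations of
$O$ in both of them tend to $0$, and hence so does $N_O(1/\delta)$.
\end{proof}

If the supports are only contained in $\Lambda_1$, the same proof gives
\eqref{eq:coef} for $r\ge4$.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
Let $\Delta>0$ with $\Delta\notin\Sigma$. There are $J$ and $C$ with the
following property. Let $O$ be supported in $\Lambda_{2^{j_0}}$, and set
$m_j=2^{j\Delta}N_O(2^j)$.
\begin{itemize}
\item[(A)] If $(m_j)$ is bounded, then $m_j\le Cm_i$ for all
$j\ge i\ge j_0+J$.
\item[(B)] If $m_{j_1}>C\max_{j_0\le j\le j_0+J}m_j$, then $m_i\le Cm_j$ for all
$j\ge i\ge j_1$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that there is $J$ such that, for all $O$ and all $j\ge j_0+J$,
\begin{equation}\label{eq:nomax}
\max_{|l|\le J}m_{j+l}\ge2m_j .
\end{equation}
Otherwise, take counterexamples with $J\to\infty$. Set $\delta=2^{-j}$ and
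normalise them so that $N_O(1/\delta)=1$. Lemma~\ref{lem:limit} applies, with
$n(r)\le Cr^{-\Delta}$ for all $r>0$. Let $r\to0$ and $r\to\infty$ in
\eqref{eq:coef}. Since $\Delta\notin\Sigma$, all the $a_\Psi$ vanish. This
contradicts $N_O(1/\delta)=1$.

Set $C=2^{J\Delta}$. Since $N_O$ is nonincreasing, $m_{i'}\le Cm_i$ for
$i'\in[i,i+J]$. Starting from an index where $m$ is positive, \eqref{eq:nomax}
yields a chain with steps of length at most $J$, along which $m$ at least
doubles at each step. The chain either ends below $j_0+J$ or tends to infinity.

In case (A), the chain from $j$ must end. So it visits $[i,i+J]$, and
$m_j\le Cm_i$. In case (B), the chain from $j_1$ cannot end. So it visits
$[i,i+J]$ for each $i\ge j_1$, whence $m_i>\max_{j_0\le j\le j_0+J}m_j$. Then
the chain from $i$ cannot end either. It visits $[j,j+J]$, and $m_i\le Cm_j$.
\end{proof}

\subsection{Proofs of the main results}

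\begin{proof}[Proof of Theorem~\ref{thm:content}]
Let $\Delta_O$ be the supremum of the $\Delta\ge0$ for which $R^\Delta N_O(R)$
is bounded, and let $\rho_O=N_O(1/\delta)$. Part 2 follows from
Lemma~\ref{lem:domination}.

\emph{Part 1.} Choose $\Delta_1<\Delta_O<\Delta_2$ so close that
$[\Delta_1,\Delta_2]\cap\Sigma\subset\{\Delta_O\}$. If $\Delta_O=0$, take
$\Delta_1=0$. By Lemma~\ref{lem:dichotomy} and monotonicity,
$\rho_O=\delta^{\Delta_O+o(1)}$, and the observable $O/\rho_O$ satisfies
\begin{equation}\label{eq:potter}
n(r)\le C\max(r^{-\Delta_1},r^{-\Delta_2}).
\end{equation}
By Lemma~\ref{lem:limit}, the coefficients $a_\Psi$ vanish outside
$\Hc_{\Delta_O}$, and they do not all vanish. Hence $\Delta_O\in\Sigma$, and
along a subsequence $F_r=r^{-\Delta_O}\Psi_O(\Phi_r)$ for some nonzero
$\Psi_O\in\Hc_{\Delta_O}$.

Now consider several observables, in the sector $k$. Replace each by its
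conditional expectation outside a small box, and split these into positive and
negative parts. By Lemma~\ref{lem:domination}, each observable then sees an
admissible environment formed by the spins and the other observables. So
Corollary~\ref{cor:insertion} lets us replace the $O_i/\rho_{O_i}$ by the
$\Psi_{O_i}(x_i)$, one at a time. By \eqref{eq:mulimit} and \eqref{eq:sign}, we
obtain the term $k$ of \eqref{eq:main}. By Lemma~\ref{lem:domination} and
Corollary~\ref{cor:tight}, the sum over $k$ converges uniformly in $\delta$.

\emph{Part 3.} Let $d_\Delta$ be the dimension of the quotient. Let $\mathcal V$
be a finite-dimensional space of observables whose nonzero elements all have
dimension $\Delta$. The hypothesis of Lemma~\ref{lem:dichotomy}(B) is an open
condition on $O$. So by compactness, \eqref{eq:potter} holds for every sequence
$O_\delta\in\mathcal V$ with $N_{O_\delta}(1/\delta)=1$. For each $\delta$, take
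a basis of $\mathcal V$ in which the norm $N_\cdot(1/\delta)$ is uniformly
comparable to the Euclidean norm. The limits of the basis vectors lie in
$\Hc_\Delta$, and they are linearly independent by Lemma~\ref{lem:limit}. Thus
$d_\Delta\le\dim\Hc_\Delta$.

Conversely, fix $\Delta'\notin\Sigma$, and let
$\Hc'=\bigoplus_{\Delta<\Delta'}\Hc_\Delta$. By density, there is a space
$\mathcal W$ of periodic cylinder functions supported in $\Lambda_1$ such that
the pairing $\sE_*[\varphi\,\Psi(\Phi_4)]$ between $\mathcal W$ and $\Hc'$ is
nondegenerate. For each $\delta$, a function $\varphi\in\mathcal W$ defines an
observable $\varphi(h)\in\Oc$. We claim that for small dyadic $\delta$, all
nonzero $\varphi\in\mathcal W$ give observables of dimension less than
$\Delta'$.

Otherwise, take counterexamples $\varphi_\delta\to\varphi\ne0$. By
Lemma~\ref{lem:dichotomy}(A), they satisfy $n(r)\le Cr^{-\Delta'}$ for large
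$r$. Letting $r\to\infty$ in \eqref{eq:coef} shows that $\varphi$ pairs to zero
with $\Hc'$, a contradiction. Therefore
$\sum_{\Delta<\Delta'}d_\Delta\ge\dim\Hc'$, and all the inequalities
$d_\Delta\le\dim\Hc_\Delta$ are equalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The limit $\Psi_O$ inherits the parities of $O$ under $h\mapsto-h$ and
$h\mapsto h+2$. The last construction above can also be carried out with
prescribed parities.

\emph{The polarisation.} It is even, and it changes sign under $h\mapsto h+2$.
The lowest dimension with these parities is $1/(2g)$, and the only field of this
dimension is $\Psi_\tau$, up to a constant. Let $O$ be an observable with these
parities and this dimension. By Theorem~\ref{thm:content},
$|\langle O\rangle_{\Lambda_R}|=R^{-1/(2g)+o(1)}$.

Now $O$ is a function of $(\tau,\eta)$ that is odd in $\tau$. Given $\eta$, the
spins $\tau$ form a ferromagnetic Ising model with $+$ boundary conditions. By
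the Edwards--Sokal coupling,
$|\langle O\rangle|\le\|O\|_\infty\sum_x\langle\tau_x\rangle$, where $x$ ranges
over the support of $O$. Hence $\Delta_\tau=1/(2g)$, and every subsequential
limit of $\tau/N_\tau(1/\delta)$ is a nonzero multiple of $\Psi_\tau$. Since
$\Psi_\tau(0)$ has mean $1$ in the unit disc, normalising by
$\langle\tau_0\rangle_{\mathbb D_\delta}$ makes this multiple equal to $1$.

\emph{The energy.} It is even and invariant under $h\mapsto h+2$. Its dimension
is not $0$, because its infinite-volume mean vanishes. With these parities,
nonconstant fields with $m=0$ have dimension at least $2$, whereas $2/g<3/2$. So
the lowest positive dimension is $2/g$, and the only field of this dimension is
$\Psi_\epsilon$. Let $O$ be an observable with these parities and this
dimension. In the Ashkin--Teller model, $O$ is a linear combination of monomials
in the edge variables $\sigma_u\sigma_v$ and $\sigma'_u\sigma'_v$.

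Let $U\ge0$, so that all couplings are ferromagnetic, and set
$d(X)=\langle X\rangle_{\Lambda_R}-\langle X\rangle_{\Z^2}$. For monomials $A$
and $B$, Lebowitz's inequality \cite{Leb} states that
\[
d(A)\ge\big|\langle AB\rangle_{\Lambda_R}\langle B\rangle_{\Z^2}
-\langle AB\rangle_{\Z^2}\langle B\rangle_{\Lambda_R}\big| .
\]
Hence $0\le d(AB)\le(d(A)+d(B))/\langle B\rangle_{\Z^2}$ when $B$ is an edge
variable. By induction, $|d(O)|\le C_O\sum_ed(\epsilon_e)$, where the sum is
over finitely many edges. Since $|d(O)|=R^{-2/g+o(1)}$, we get
$\Delta_\epsilon=2/g$. We conclude as for $\tau$.

Formula \eqref{eq:main} now follows from Theorem~\ref{thm:content}. No
subsequence is needed, since all limits have been identified.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Applied to one point in the disc of radius $s$, Theorem~\ref{thm:main} gives
$\rho_O(\delta/s)/\rho_O(\delta)\to s^{-\Delta}$, locally uniformly in $s$,
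where $\Delta$ is the stated index. This is the regular variation. The proof of
Theorem~\ref{thm:content} also applies in the plane. It shows that the
normalised two-point functions of $\tau$ and $\epsilon$ converge to
$\sE_*[\Psi_O(x)\Psi_O(y)]=\frac12|x-y|^{-2\Delta}$.

For the spins, condition on the outermost open $+$ polygon in
$\Lambda_{M^2}\setminus\Lambda_M$. By \eqref{eq:arm}, the absence of such a
polygon contributes at most $CM^{-c}\rho_\sigma^n$. So it suffices to compute
the limit of $\Ic_D\Theta_g/\Theta_2$ as $D$ exhausts the plane. The function
$\Ic_D$ converges to the last factor in the statement.

Let $k^0=(1,0,1,\dots,0,1)$. Adding $k^0$ to $k$ corresponds to adding $2$ to
$u$ near the points $z_j$. Completing the square, we can write
\[
\En(u_{k+mk^0})=g\,Q_D(k)+g\,\varepsilon_D\,(m+m_k)^2,\qquad m\in\Z,
\]
where $Q_D$, $\varepsilon_D$ and $m_k$ do not depend on $g$. The point at
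infinity has zero capacity. So as $D$ increases to $\C$, we have
$\varepsilon_D\to0$, and $gQ_D(k)$ decreases to the minimal action in the plane.
The sum over $m$ is asymptotic to $\sqrt{\pi/(g\varepsilon_D)}$, uniformly in
$k$. Hence $\Theta_g/\Theta_2\to\sqrt{2/g}\;\Theta^\C_g/\Theta^\C_2$. For $n=2$
the limit is $g^{-1/2}|z_1-z_2|^{-1/4}$, which gives the remaining exponent.
\end{proof}

\end{document}
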